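\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\def\e{\varepsilon}
\def\a{\alpha}
\def\vp{\varphi}
\def\la{\langle}
\def\ra{\rangle}
\def\E{\mathbf E}
\def\P{\mathbf P}
\def\R{\mathbb R}
\def\F{\mathcal F}
\def\sign{\operatorname{sign}}
\newcommand{\pf}[1]{\bigskip\noindent{\it Proof of #1.}}
\newcommand{\step}[1]{\medskip\noindent{\it #1.}}

\begin{document}
\title{Rigorous Solution of the Gardner Problem\\ for Tree-like Multilayer Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the typical volume of couplings and the storage capacity of a network
of $K$ hidden threshold units with disjoint receptive fields, an arbitrary
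fixed output rule and Gaussian patterns. Both are given by a variational formula
of Parisi type. For the committee machine we prove that the capacity per coupling
converges, as $K\to\infty$, to a finite constant $\a_*$. We give a formula for
$\a_*$ and show that $2\le\a_*<10.02$. This disproves the law
$\frac{16}{\pi}\sqrt{\log K}$, accepted in the physics literature since 1995.
For the parity machine we confirm the predicted logarithmic growth.
\end{abstract}

\section{Introduction}

A basic question about a neural network is how many random associations it can
store per adjustable coupling. Gardner \cite{G} proposed to answer it by
computing the volume of the couplings which store the data. Her formula for a
single neuron was proved by Shcherbina and Tirozzi \cite{ST}, who used the
convexity of the set of solutions. Soon after \cite{G} the same question was
asked for networks with hidden units. Here the solutions form a union of
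convex cells, and the argument based on convexity no longer applies.

The standard model is the tree network. It has $K$ hidden units with $n$ inputs
each, hence $N=Kn$ couplings $J=(J_1,\dots,J_K)$, where $J_k$ belongs to the
unit sphere $S^{n-1}$. We are given $p$ patterns
$\xi^\mu=(\xi^\mu_1,\dots,\xi^\mu_K)$, made of standard Gaussian vectors of
$\R^n$, and labels $y^\mu=\pm1$ with equal probabilities, all independent. Put
\[
h^\mu=h^\mu(J)=\big((\xi_1^\mu,J_1),\dots,(\xi_K^\mu,J_K)\big).
\]
The output is $f(\sign h_1,\dots,\sign h_K)$, where the \emph{decoder}
$f:\{\pm1\}^K\to\{\pm1\}$ is a fixed non-constant function. It may represent any
number of further layers with fixed couplings. With $dJ$ the uniform probability
measure on $(S^{n-1})^K$, the Gardner volume is
\begin{equation}\label{Theta}
\Theta_{n,p}=\int dJ\prod_{\mu=1}^p\mathbf 1\{f(\sign h^\mu(J))=y^\mu\}.
\end{equation}
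The data can be stored (with non-zero fields $h_k^\mu$) if and only if
$\Theta_{n,p}>0$. We study the limit $n\to\infty$, $p/N\to\a$. The two classical
examples are the \emph{committee machine}, where $K$ is odd and $f$ is the
majority ${\rm Maj}_K$, and the \emph{parity machine}, where $f$ is the product
${\rm Par}_K$.

For $K=1$ the critical value of $\a$ is $2$ \cite{C}. By counting, Mitchison and
Durbin \cite{MD} showed that it is $O(\log K)$ for any decoder. The replica
computation of Barkai, Hansel and Kanter \cite{BHK} indicated that the parity
machine attains this order. For the committee machine the replica symmetric
answer is of order $\sqrt K$, and so it is wrong \cite{BHS,EK}. Monasson and
Zecchina \cite{MZ} then derived, by a replica analysis of the internal
representations, the law
\begin{equation}\label{MZ}
\a_c({\rm Maj}_K)\sim\frac{16}{\pi}\sqrt{\log K},\qquad K\to\infty.
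\end{equation}
It became a textbook result \cite{EV}. It also underlies the view that a wide
network of threshold units stores infinitely more per coupling than a
wide network of rectified linear or smooth units \cite{BMZ,ZP}. On the rigorous
side, upper bounds for fixed $K$ were given by Stojnic \cite{St}. For a single
spherical neuron with a non-concave potential the free energy was determined
only recently \cite{O}; see also \cite{CM}, and \cite{AL} for the capacity with
a negative margin. As far as we know, even the existence of the capacity was open
for the committee and parity machines.

In this paper we solve the problem (\ref{Theta}) for every $K$ and $f$, and we
show that (\ref{MZ}) is false: the capacity of the committee machine has a finite
limit. There are three steps, Theorems \ref{t1}, \ref{t2} and \ref{t3}.

In the first step the indicators in (\ref{Theta}) are replaced by bounded
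weights, and the free energy is computed. The upper bound uses the contact point
argument of Mourrat \cite{M}, which is also the approach taken for the perceptron
in \cite{O,CM}. The lower bound follows the cavity scheme of Aizenman, Sims and
Starr \cite{ASS}. It is short because deleting one input of each unit amounts to
adding one pattern whose weight is a $\delta$-function. Both bounds rely on
Panchenko's ultrametricity and synchronisation theorems \cite{P2,P3}.

The second step is the passage to hard constraints. As in \cite{ST}, it needs a
separate argument. We have to correct the few errors left by the soft model.
Above the capacity we also have to exclude cells of arbitrarily small volume. Both
tasks are reduced to one statement about systems of linear inequalities.

The third step is the limit $K\to\infty$. The central limit theorem identifies
the limit of the soft model, but it says nothing about storage without errors.
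We first obtain a positive margin for most patterns. Then a small fraction of the
hidden units repairs the other patterns in several rounds, in the spirit of the
algorithm of Kim and Roche \cite{KR} for the binary perceptron.

Section 2 contains the definitions and the statements, and Section 3 their
proofs. The lemmas are stated where they are needed and are proved in Section 4.

\section{Main Results}

We write $|\cdot|$ for the Euclidean norm, $x_\pm=\max(\pm x,0)$, $\theta$ for
the indicator of $(0,\infty)$, and $G$ for a standard Gaussian variable or vector.
Inequalities between vectors are understood coordinatewise.

A \emph{path} is a non-decreasing step function $q=(q_1,\dots,q_K):[0,1)\to[0,1)^K$.
We write
\[
q(s)=q^l\quad(m_l\le s<m_{l+1}),\qquad 0=m_0<m_1<\dots<m_r<m_{r+1}=1,
\]
and set $q^{-1}=0$, $q^{r+1}=(1,\dots,1)$. Let $z^0,\dots,z^{r+1}\in\R^K$ have
independent centred Gaussian coordinates with variances $q_k^l-q_k^{l-1}$.
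For a potential $\vp:\{\pm1\}\times\R^K\to[-\infty,\infty)$, bounded from above,
define
\begin{equation}\label{V}
X_{r+1}(h)=\vp(y,h),\qquad
X_{l-1}(h)=\frac1{m_l}\log\E_{z^l}e^{m_lX_l(h+z^l)},\qquad
V(\vp,q)=\E X_0(z^0),
\end{equation}
where the last average includes the label $y$. The entropy of a path is the
Crisanti--Sommers expression \cite{CS}
\begin{equation}\label{S}
S(q)=\frac1{2K}\sum_{k=1}^K\int_0^1\Big(\frac1{\chi_{q_k}(x)}-\frac1{1-x}\Big)dx,
\qquad \chi_{q_k}(x)=\int_0^1\big(1-\max\{x,q_k(s)\}\big)ds.
\end{equation}
The integrand is non-negative and vanishes near $x=1$. Finally, put
\[
\F(\a,\vp)=\inf_q\big[\a V(\vp,q)+S(q)\big],\qquad
Z_{n,p}(\vp)=\int dJ\exp\Big\{\sum_{\mu=1}^p\vp(y^\mu,h^\mu(J))\Big\}.
\]

\begin{theorem}\label{t1}
Let $\vp$ be a bounded Borel function, $n\to\infty$ and $p/N\to\a>0$. Then
$N^{-1}\E\log Z_{n,p}(\vp)\to\F(\a,\vp)$. For every $\e>0$ the probability that
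$|N^{-1}\log Z_{n,p}(\vp)-\F(\a,\vp)|>\e$ is exponentially small in $n$.
\end{theorem}

For $K=1$ and continuous $\vp$ this limit was found in \cite{O}.
Now let $\vp_f(y,h)=0$ if $f(\sign h)=y$, and $\vp_f(y,h)=-\infty$ otherwise.
The function $\F(\a,\vp_f)$ is non-increasing in $\a$. Define
\[
\a_c(f)=\sup\{\a\ge0:\ \F(\a,\vp_f)>-\infty\}.
\]

\begin{theorem}\label{t2}
For every $K$ and every decoder $f$ we have $0<\a_c(f)<\infty$. Let $n\to\infty$
and $p/N\to\a>0$. If $\a<\a_c(f)$, then
\[
N^{-1}\log\Theta_{n,p}\to\F(\a,\vp_f)\quad\text{in probability}.
\]
If $\a>\a_c(f)$, then $\P\{\Theta_{n,p}>0\}$ is exponentially small in $n$.
\end{theorem}

For $K=1$ and a constant path, $\a V(\vp_f,q)+S(q)$ is Gardner's expression at
zero margin.

To describe the wide committee machine, associate with a path $q$ of any
dimension $K$ the scalar path
\[
\hat q(s)=\frac1K\sum_{k=1}^K\rho(q_k(s)),\qquad\rho(x)=\frac2\pi\arcsin x .
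\]
For a function $\vp$ of one real variable put
\begin{equation}\label{star}
\F_\infty(\a,\vp)=\inf_{K\ge1}\inf_q\big[\a V(\vp,\hat q)+S(q)\big],\qquad
\a_*=\sup\{\a\ge0:\ \F_\infty(\a,\log\theta)>-\infty\}.
\end{equation}

\begin{theorem}\label{t3}
As $K\to\infty$ through odd values, $\a_c({\rm Maj}_K)\to\a_*$. Moreover,
\[
2\le\a_*\le\frac{12}\pi\int_0^1\frac{dx}{(1-x^2)^{3/4}}<10.02 .
\]
\end{theorem}

The effective overlap $\rho(q)$ appears already in \cite{BHS,EK}. A functional of
the type (\ref{star}), with equal paths for all units, was obtained by the replica
method in \cite{AMZ}. The path which gives our upper bound breaks the replica
symmetry on an unbounded number of scales of $1-q$. We do not compute $\a_*$
numerically.

For the parity machine the prediction of \cite{BHK} is correct.

\begin{corollary}\label{c1}
For all large $K$, $\ |\a_c({\rm Par}_K)-\log_2(K\log_2K)|\le2$.
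\end{corollary}

The results above concern Gaussian patterns and the limit $n\to\infty$ taken
first. The failure of (\ref{MZ}) does not depend on these choices, and it persists
when the second layer is adjustable. The proof of the next statement is short
and does not use the theorems.

\begin{proposition}\label{p1}
Let the patterns have independent standard Gaussian or symmetric $\pm1$
components. For all $n,K,p$, the probability that there are $J$ with non-zero
fields and $w\in\R^K$ such that $y^\mu\sum_kw_k\sign h_k^\mu(J)>0$ for all $\mu$
is at most $C\sqrt{N/p}$. Here $C$ is an absolute constant.
\end{proposition}

\section{Proof of the Main Results}

\noindent{\it Proof of Theorem \ref{t1}.}
Changing one pattern changes $\log Z_{n,p}$ by at most $2\|\vp\|_\infty$. By the
bounded differences inequality it suffices to prove the convergence of the mean.
In this proof constants may depend on $K$, $\a$ and $\vp$.

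We use two known facts. Let $(v_\gamma)_{\gamma\in\mathbb N^r}$ be the weights of
the Ruelle cascade with parameters $m_1,\dots,m_r$, and let $\gamma\wedge\gamma'$ be
the length of the common initial segment of two leaves. Attach independent marks
to the vertices of the tree, identically distributed on each level. Let $X(\gamma)$
be a given function of the marks between the root and $\gamma$. Let $X_0$ be the
function of the root mark obtained from it by the recursion (\ref{V}) over the
levels $r,\dots,1$, and assume that it is finite.

\smallskip
{\bf (A)} (\cite[Chapter 2]{P1}.) {\it The variable
$\log\sum_\gamma v_\gamma e^{X(\gamma)}-X_0$ is the difference of two copies of the
logarithm of the total mass of the unnormalised cascade. In particular, its mean is
zero and its variance is bounded in terms of the $m_l$ only. If $\gamma,\gamma'$ are
sampled independently with weights proportional to $v_\gamma e^{X(\gamma)}$, the
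averaged probability of $\gamma\wedge\gamma'\ge l$ is $1-m_l$.}
\smallskip

The \emph{array of a random measure} $\la\cdot\ra$ on $(S^{n-1})^K$ is
$R^{ij}=((J_k^i,J_k^j))_{k\le K}$, where $J^1,J^2,\dots$ are independent samples
from it. The \emph{array of a path} $q$ is $R^{ij}=q^{\gamma^i\wedge\gamma^j}$ for
$i\ne j$ and $R^{ii}=(1,\dots,1)$, where the $\gamma^i$ are sampled from
$(v_\gamma)$. Limits of arrays are taken in law, after averaging over all
randomness.

\smallskip
{\bf (B)} (\cite{P2,P3}, \cite[Chapter 2]{P1}.) {\it Let $R$ be a limit of arrays of
random measures. Suppose that for all $j\ge2$, all bounded continuous
functions $\psi$ of $(R^{ii'})_{i,i'\le j}$ and all monomials $M$ in $K$ variables
\begin{equation}\label{GG}
j\,\E\psi M(R^{1,j+1})=\E\psi\,\E M(R^{12})+\sum_{i=2}^j\E\psi M(R^{1i}).
\end{equation}
Then $R$ is a limit of arrays of paths.}
\smallskip

Indeed, under the Ghirlanda--Guerra identities (\ref{GG}) the overlaps $R_k^{ij}$
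are non-negative and are non-decreasing Lipschitz functions of $\sum_kR_k^{ij}$.
The array of these sums is a limit of cascade arrays.

\begin{lemma}\label{l1}
(a) If $|\vp|,|\vp'|\le b$, then both $|V(\vp,q)-V(\vp',q)|$ and
$p^{-1}|\E\log Z_{n,p}(\vp)-\E\log Z_{n,p}(\vp')|$ are at most
$e^{2b}\E|\vp(y,G)-\vp'(y,G)|$.

(b) If $\vp$ is smooth and bounded together with its derivatives, then for any two
paths
\[
V(\vp,\tilde q)\le V(\vp,q)+C\max_{k,s}\int_s^1(q_k-\tilde q_k).
\]

(c) Let the arrays of random measures $\la\cdot\ra_n$ and the arrays of paths
$q^{(i)}$ have the same limit. Let $\vp$ be continuous, with
$-C(1+|h|^2)\le\vp\le C$. Then, for $j$ patterns independent of $\la\cdot\ra_n$,
\[
\lim_n\E\log\Big\la\exp\sum_{\mu\le j}\vp(y^\mu,h^\mu)\Big\ra_n=j\lim_iV(\vp,q^{(i)}).
\]
\end{lemma}

By (a) we may assume that $\vp$ is as in (b). We now extend the model. Fix the
$m_l$. Let $\tau$ be a non-decreasing step function with values
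$\tau^l\in[0,\infty)^K$ on the intervals $[m_l,m_{l+1})$. Let $\zeta_k(\gamma)\in\R^n$
be sums of Gaussian marks along the tree, whose coordinates are independent and have
covariance $\tau_k^{\gamma\wedge\gamma'}$. Enumerate the non-constant monomials as
$M_1,M_2,\dots$ with $\deg M_j\le j$. Let $g_j(J)$ be independent centred Gaussian
fields with covariances $M_j(R^{12})$. Let $\pi(\lambda)$ be a Poisson variable with mean
$\lambda$. For $u\in[0,2]^{\mathbb N}$ and $\Lambda>0$ put
\[
H(J,\gamma)=\sum_{\mu\le\pi(\lambda)}\vp(y^\mu,h^\mu)
+\sum_k\Big(\sqrt n\,(J_k,\zeta_k(\gamma))-\frac n2\tau_k^r\Big)
+\Lambda\sum_j2^{-j}u_jg_j(J),
\]
\[
\Phi_n(\lambda,\tau,u)=\E\log\sum_\gamma v_\gamma\int e^{H(J,\gamma)}dJ,
\]
and let $\la\cdot\ra$ be the corresponding Gibbs average. The function $\Phi_n$ is
convex in $u$, and Gaussian integration by parts gives
\begin{equation}\label{du}
0\le\partial_{u_j}\Phi_n\le4^{1-j}\Lambda^2 .
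\end{equation}
We always take $\Lambda$ of order $n^{7/16}$, so the last term of $H$ changes
$\Phi_n$ by $o(n)$. Call a point $u\in[\frac12,\frac32]^{\mathbb N}$ \emph{regular} if for
all $j$, with $e_j$ the $j$-th coordinate vector and $\eta=n^{-1/4}$,
\[
\partial^2_{u_j}\Phi_n\le2n,\qquad
\Phi_n(u+\eta e_j)+\Phi_n(u-\eta e_j)-2\Phi_n(u)\le2n\eta^2 .
\]

\begin{lemma}\label{l2}
Let $n\to\infty$, with $\lambda=O(n)$, $\tau$ bounded and $u$ regular. Then any limit of the
arrays of $\la\cdot\ra$ is a limit of arrays of paths. For given $\lambda$ and $\tau$, the
points of $[\frac12,\frac32]^{\mathbb N}$ which are not regular have product Lebesgue
measure $O(n^{-1/8})$.
\end{lemma}

\begin{lemma}\label{l3}
For every path $q$ with the same $m_l$ and every $\tau$,
\[
\frac1n\Phi_n(0,\tau,0)+\frac12\sum_k\int_0^1\tau_kq_k\le KS(q)
+\frac{C(q)}n\Big(\log n+\sum_k\tau_k^r\Big).
\]
\end{lemma}

\step{Upper bound}
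Fix a path $q$ and $\e>0$, and take $\Lambda=n^{7/16}$. For $0\le t\le\a K$ consider
\[
\Psi(t,\tau,u)=\frac1n\Phi_n(tn,\tau,u)+\frac12\sum_k\int_0^1\tau_kq_k
-t\,(V(\vp,q)+\e)-\sum_j2^{-j}(u_j-1)^2 .
\]
Apply Lemma \ref{l3} to the path $q$ increased by a small constant. Since
$\int\tau_k\ge(1-m_r)\tau_k^r$, we get $\Psi\le C-c\sum_k\tau_k^r$ for large $n$, with
$C,c>0$ independent of $n$. Hence $\Psi$ has a point of maximum, at which $\tau$ is
bounded uniformly in $n$. At this point (\ref{du}) gives $|u_j-1|\le C\Lambda^2/n$, and
then maximality in each $u_j$ shows that $u$ is regular.

Suppose that $t>0$ at the maximum for infinitely many $n$. Then
$\partial_t\Psi\ge0$, that is,
\begin{equation}\label{dt}
\E\log\la e^{\vp(y,h)}\ra\ge V(\vp,q)+\e,
\end{equation}
where $(y,h)$ corresponds to a new pattern. We are also allowed to increase
$\tau_k^l,\dots,\tau_k^r$ by a common amount. The derivative of $\Psi$ in this direction
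is non-positive, which means that
\[
\E\la R_k^{12}\mathbf 1\{\gamma^1\wedge\gamma^2\ge l\}\ra\ge\int_{m_l}^1q_k,
\qquad l=0,\dots,r .
\]
Let $Q_k$ be the quantile function of $R_k^{12}$ under $\E\la\cdot\ra$. By (A) the left
side is at most $\int_{m_l}^1Q_k$. The function $s\mapsto\int_s^1Q_k$ is concave, while
$\int_s^1q_k$ is affine between the points $m_l$. Therefore
$\int_s^1Q_k\ge\int_s^1q_k$ for all $s$.

By Lemma \ref{l2}, along a subsequence the
arrays have the same limit as the arrays of some paths $q^{(i)}$. The quantile
function of $R_k^{12}$ for the path $q^{(i)}$ is $q_k^{(i)}$, so
$\max_{k,s}\int_s^1(q_k-q_k^{(i)})\to0$. By Lemma \ref{l1}(b),(c), the left side of
(\ref{dt}) has a limit not exceeding $V(\vp,q)$. This is a contradiction.

Thus for large $n$ the maximum is attained at $t=0$, and by Lemma \ref{l3} it is at most
$KS(q)+o(1)$. Evaluate $\Psi$ at $t=\a K$, $\tau=0$, $u_j\equiv1$. Since
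$\E|\pi(\a N)-p|=o(n)$, we obtain
\[
\limsup N^{-1}\E\log Z_{n,p}\le\a(V(\vp,q)+\e)+S(q).
\]

\step{Lower bound}
Now $\tau=0$, and we omit it. For $0<\e<1$ let
$\psi_\e(h)=-|h|^2/2\e-\frac K2\log\e$.

\begin{lemma}\label{l4}
(a) For every path, $-V(\psi_\e,q)\ge KS(q/(1+\e))$.

(b) Let $\lambda\le\a Kn$. With the same $\lambda,u,\Lambda$ in both dimensions, and
uniformly in $u$,
\[
\Phi_n(\lambda,u)-\Phi_{n-1}(\lambda,u)\ge-\E\log\la e^{\psi_\e(h)}\ra-C\e-o(1).
\]
Here $\la\cdot\ra$ is taken in dimension $n$, and $h$ corresponds to a new pattern.
\end{lemma}

Let $n_0\to\infty$, $\Lambda=n_0^{7/16}$ and $\e n_0<n\le n_0$. Put
$\Delta_n(u)=\Phi_n(\a Kn,u)-\Phi_{n-1}(\a K(n-1),u)$. Let $\la\cdot\ra$ correspond to
dimension $n$ and $\lambda=\a K(n-1)$. By Lemma \ref{l4}(b),
\[
\Delta_n(u)\ge\E\log\Big\la\exp\sum_{\mu\le\pi(\a K)}\vp(y^\mu,h^\mu)\Big\ra
-\E\log\la e^{\psi_\e(h)}\ra-C\e-o(1),
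\]
where all the patterns shown are new. The right side is bounded from below by a constant
depending on $\e$. Take any sequence of pairs $(n,u)$ with $u$ regular. By Lemmas \ref{l2} and
\ref{l1}(c), along a subsequence the right side tends to
\[
\lim_i\big[\a KV(\vp,q^{(i)})-V(\psi_\e,q^{(i)})\big]-C\e\ \ge\ K\F(\a,\vp)-C'\e .
\]
In the last step we used Lemma \ref{l4}(a), and Lemma \ref{l1}(b) to replace $q^{(i)}$ by
$q^{(i)}/(1+\e)$ in $V(\vp,\cdot)$. Since the sequence was arbitrary,
$\Delta_n(u)\ge K\F(\a,\vp)-C'\e-o(1)$ uniformly over $n$ and regular $u$. By Lemma
\ref{l2} the same bound holds for the average of $\Delta_n$ over
$u\in[\frac12,\frac32]^{\mathbb N}$. Sum over $n$, and note that the term
$\Phi_{\lfloor\e n_0\rfloor}$ left by the telescoping is at most $C\e n_0+o(n_0)$ in
absolute value. We get $\liminf N^{-1}\E\log Z_{n,p}\ge\F(\a,\vp)-C\e$, and
Theorem \ref{t1} follows. \qed

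\pf{Theorem \ref{t2}}
Let $\vp_\beta=\max(\vp_f,-\beta)$. By monotone convergence
$V(\vp_\beta,q)\downarrow V(\vp_f,q)$ as $\beta\to\infty$, so
$\F(\a,\vp_\beta)\downarrow\F(\a,\vp_f)$. As $\Theta_{n,p}\le Z_{n,p}(\vp_\beta)$, Theorem
\ref{t1} shows that
\begin{equation}\label{up}
\P\{\Theta_{n,p}\ge e^{Nx}\}\ \text{ is exponentially small for each real }x>\F(\a,\vp_f).
\end{equation}

Let $\Xi_k$ be the $p\times n$ matrix with rows $\xi_k^\mu$, and let $\circ$ denote the
coordinatewise product. Up to an exponentially small probability,
$|\xi_k^\mu|\le2\sqrt n$ for all $k,\mu$, and we assume this. A family of vectors
$\sigma_k\in\{\pm1\}^p$ is \emph{correct} if $f(\sigma_1^\mu,\dots,\sigma_K^\mu)=y^\mu$
for all $\mu$.

We first show how a margin produces volume. Let $\mathcal G$ be a set such that for
each $J\in\mathcal G$ there are a correct $\sigma$ and vectors $z_k$ with $|z_k|\le d$ and
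$\sigma_k\circ\Xi_k(J_k+z_k)\ge\eta$ for all $k$. Then for any $t>0$
\begin{equation}\label{vol}
\Theta_{n,p}\ge e^{-Nd^2/2t^2}\ \P\{|G|<\eta/2t\}^{Kp}\int_{\mathcal G}dJ .
\end{equation}
Indeed, let $g_k$ be independent Gaussian vectors with covariance $I/n$. The direction of
$J_k+tg_k$ is uniform, so $\Theta_{n,p}=\int dJ\,\P_g\{J+tg\text{ stores the data}\}$. For
$J\in\mathcal G$ it is enough that each $g_k-z_k/t$ lies in the symmetric set
$\{x:|(\xi_k^\mu,x)|<\eta/t\ \text{for all }\mu\}$. A shift of a symmetric set by $z_k/t$
multiplies its Gaussian measure by at least $e^{-n|z_k|^2/2t^2}$. By \v Sid\'ak's
inequality \cite{Si}, the measure of an intersection of symmetric slabs is at least the
product of their measures. This gives (\ref{vol}).

The vectors $z_k$ will come from the next two lemmas.

\begin{lemma}\label{l5}
Let $A\ge2$, $p\le An$, $0<\delta\le\frac12$ and $B=3\sqrt A$. There is $c=A^{-C(\delta)}$
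such that a $p\times n$ standard Gaussian matrix $\Xi$ has the following properties, up to an
exponentially small probability. First, $\|\Xi\|\le B\sqrt n$. Second, any submatrix formed
by $m\le2n$ rows with $|m-n|\ge\delta n$ has all its $\min(m,n)$ singular values at least
$c\sqrt n$.
\end{lemma}

\begin{lemma}\label{l6}
Let $\|\Xi\|\le B\sqrt n$, and let $|\Xi^Tx|\ge c\sqrt n|x|$ for all $x$ with at most
$m+m'$ non-zero coordinates. Let $b\in\R^p$ have at most $m$ coordinates smaller than
$\eta>0$, and let $|b_-|\le c\eta\sqrt{m'}/4B$. Then there is $z$ with $b+\Xi z\ge0$ and
$|z|\le2|b_-|/(c\sqrt n)$.
\end{lemma}

The hypotheses on $\Xi$ do not change when rows are multiplied by signs. Below $A=2+\a K$.

\step{Below the capacity}
Let $\F=\F(\a,\vp_f)>-\infty$, and fix a small $\nu>0$. Consider the set of $J$ for which
some unit $k$ has $|h_k^\mu|<2\eta$ for more than $\nu n$ patterns. Its expected volume is at most
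$K2^p(2\eta)^{\nu n}$. Choose $\eta=\eta(\nu)$ so that this is less than $e^{N(\F-1)}$.
For any fixed $\beta$ we have $Z_{n,p}(\vp_\beta)\ge e^{N(\F-\nu)}$ with probability tending to one.
So the Gibbs measure $\la\cdot\ra$ of this set, for the potential $\vp_\beta$, tends to zero in
probability.

Let $I_\mu(J)$ be the indicator of an error on pattern $\mu$. Jensen's inequality gives
$\log Z_{n,p}\le-\beta\la\sum_\mu I_\mu\ra$, so $\E\la I_\mu\ra\le C/\beta$ for large $n$. Let
$\la\cdot\ra_\mu$ be the Gibbs average without pattern $\mu$. On errors the weight
$e^{\vp_\beta}$ takes its smallest value, and hence
$\E\la|h^\mu|^4I_\mu\ra\le\E\la|h^\mu|^4\ra_\mu\le C$. Consequently
$\E\la|h^\mu|^2I_\mu\ra\le C\beta^{-1/2}$.

For a given $J$ define a correct $\sigma$ by taking
$\sigma^\mu=\sign h^\mu$ if $I_\mu=0$, and any element of $f^{-1}(y^\mu)$ otherwise. Let
$\mathcal G$ be the set of $J$ such that for all $k$
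\[
\#\{\mu:|h_k^\mu|<2\eta\}\le\nu n,\qquad|(\sigma_k\circ\Xi_kJ_k)_-|^2\le\nu\eta^2n .
\]
By Markov's inequality, with probability at least $1-C(\nu)\beta^{-1/2}-o(1)$ the Gibbs measure
of $\mathcal G$ is at least $\frac12$, and
$\int_{\mathcal G}dJ\ge\frac12Z_{n,p}\ge\frac12e^{N(\F-\nu)}$.

For $J\in\mathcal G$ put $b=\sigma_k\circ\Xi_kJ_k-\eta$. At most $2\nu n$ coordinates of $b$
are smaller than $\eta$, and $|b_-|\le3\eta\sqrt{\nu n}$. For small $\nu$, Lemma \ref{l5}
with $\delta=\frac12$ and Lemma \ref{l6} with $m'=\lfloor n/4\rfloor$ give $z_k$ with
$\sigma_k\circ\Xi_k(J_k+z_k)\ge\eta$ and $|z_k|\le6\eta\sqrt\nu/c$. Here $c$ does not depend on
$\nu$. With $t=\eta\nu^{1/4}$, inequality (\ref{vol}) becomes
\[
N^{-1}\log\Theta_{n,p}\ge\F-\nu-18c^{-2}\sqrt\nu+\a K\log\P\{|G|<\tfrac12\nu^{-1/4}\}-o(1).
\]
Let $n\to\infty$, then $\beta\to\infty$, and then $\nu\to0$. Together with (\ref{up}) this proves
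the convergence for $\a<\a_c(f)$.

\step{Above the capacity}
We prove a stronger statement, which is also needed for Theorem \ref{t3}.

\begin{proposition}\label{p2}
Let $0<\delta\le\frac12$ and $\a>(1+\delta)\a_c(f)$. Put $\eta=(2+\a K)^{-C_1(\delta)}$, where
$C_1(\delta)$ is large enough and depends on $\delta$ only. Then the probability that there are
$J$ and a correct $\sigma$ with
\begin{equation}\label{almost}
|(\sigma_k\circ\Xi_kJ_k)_-|\le\eta\sqrt n\qquad(k=1,\dots,K)
\end{equation}
is exponentially small in $n$.
\end{proposition}

To see this, add independent Gaussian columns to each $\Xi_k$, obtaining a matrix $\Xi_k'$ with
$n'=\lceil(1+\delta)n\rceil$ columns. Apply Lemma \ref{l5}, with $\delta/4$ in place of $\delta$,
to all these matrices. Suppose that (\ref{almost}) holds. Fewer than
$\lceil(1+\delta/4)n\rceil$ of the numbers $|h_k^\mu|$ are smaller than $c/2$, since otherwise the
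corresponding submatrix would map $J_k$ to a vector shorter than $c\sqrt n$. At most
$4\eta^2n/c^2$ of the numbers $\sigma_k^\mu h_k^\mu$ are $\le-c/2$. So, if $C_1(\delta)$ is large,
the vector $b=\sigma_k\circ\Xi_kJ_k-2\eta$ has at most $(1+3\delta/8)n$ coordinates smaller than $c/4$.
Also $|b_-|\le3\eta\sqrt{An}$.

Since $(1+\delta/2)n\le(1-\delta/4)n'$, we can apply Lemma \ref{l6} to $\Xi_k'$ with
$m'=\lfloor\delta n/8\rfloor$ and with $c/4$ in place of $\eta$. For large $C_1(\delta)$ it gives a correction of
$J_k$ of norm at most one. After normalisation we get unit vectors $J_k'\in\R^{n'}$ with
$\sigma_k\circ\Xi_k'J_k'\ge\eta$. Now (\ref{vol}) in dimension $n'$, with $\mathcal G$ the whole
space, $d=2$ and $t=1$, shows that $\Theta_{n',p}\ge e^{-Cn}$, with $C$ independent of $n$. But
$p/Kn'\to\a/(1+\delta)>\a_c(f)$, so by (\ref{up}) this is exponentially unlikely. Proposition \ref{p2}
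is proved.

An exact solution satisfies (\ref{almost}), so the last statement of the theorem follows.
Any $p\le n$ patterns can be stored, whence $\a_c(f)\ge1/K$. For $p\ge n$ one unit produces at most
$(ep/n)^n$ sign vectors \cite{C}, so $\P\{\Theta_{n,p}>0\}\le2^{-p}(ep/n)^N$. As in \cite{MD}, this gives
\begin{equation}\label{count}
\a_c(f)\log2\le\log(eK\a_c(f))
\end{equation}
and $\a_c(f)<\infty$. \qed

\pf{Theorem \ref{t3}}
The majority is an odd function, so we may replace $\xi^\mu$ by $y^\mu\xi^\mu$ and assume that
all labels equal $1$. Put $T_K(h)=K^{-1/2}\sum_k\sign h_k$. For any $K$ and any function $\vp$ on
$\R$ let $\F_K(\a,\vp)=\F(\a,\vp(T_K))$.

\begin{lemma}\label{l7}
If $\vp$ is bounded and Lipschitz, then $\F_K(\a,\vp)\to\F_\infty(\a,\vp)$ as $K\to\infty$.
\end{lemma}

\begin{lemma}\label{l8}
Let $q$ be a path, $Q=\hat q$ and $\chi=\chi_Q(0)$. Then:

(a) $S(Q)\le S(q)$ and $1/\chi\le4S(Q)+2$;

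(b) $V(\log\theta,Q)\le-1/4\chi$;

(c) for bounded $\vp$ and $\kappa,\delta>0$,
$\ V\big((1+\delta)\vp(\cdot-\kappa),Q\big)\ge(1+\delta)\big(V(\vp,Q)-\kappa^2/2\delta\chi\big)$.
\end{lemma}

\step{Bounds on $\a_*$}
For $K=1$ the capacity is $2$ \cite{C}. By Theorem \ref{t2}, $\a V(\log\theta,Q)+S(Q)$ is therefore bounded
from below over scalar paths when $\a<2$. Lemma \ref{l8}(a) gives $\a_*\ge2$.

For the upper bound take $K=1$ in (\ref{star}). Let $g(x)=(1-x^2)^{3/4}$, and let $q$ be the
non-decreasing function with
\[
\chi_q(x)=\min\{\e g(x),1-x\}.
\]
It exists because the right side is concave: $q$ is the quantile function of the distribution
function $m=-\chi_q'$. We have $m=-\e g'$ on $[0,x_\e)$ and $m=1$ on $[x_\e,1]$, where
$0<1-x_\e=O(\e^4)$. Thus
\[
S(q)\le\frac1{2\e}\int_0^1\frac{dx}{g},\qquad
\chi_{\hat q}(0)=\int_0^1\rho'm\le\frac{3\e}\pi\int_0^1\frac{x\,dx}{(1-x^2)^{3/4}}+1-\rho(x_\e)
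=\frac{6\e}\pi+O(\e^2).
\]
Approximate $q$ uniformly by step functions with values in $[0,x_\e]$ and use Lemma \ref{l8}(b):
\[
\F_\infty(\a,\log\theta)\le\frac1\e\Big(\frac12\int_0^1\frac{dx}g-\frac{\pi\a}{24}+O(\e)\Big).
\]
Letting $\e\to0$ we obtain the stated bound. Its value is
$\frac{6\,\Gamma(1/4)}{\sqrt\pi\,\Gamma(3/4)}=10.015\ldots$

\medskip
Let $U(x)=\min(x_-,1)$. Call $\a>0$ \emph{admissible} if $\F_\infty(\a,-\beta U)=o(\beta)$ as
$\beta\to\infty$. Every $\a<\a_*$ is admissible, because $\log\theta\le-\beta U\le0$. The
convergence of $\a_c({\rm Maj}_K)$ to $\a_*$ is a consequence of this and of two claims:
\begin{itemize}
\item[(i)] every positive $\a<\limsup_K\a_c({\rm Maj}_K)$ is admissible;
\item[(ii)] if $\a$ is admissible, then $\a\le\liminf_K\a_c({\rm Maj}_K)$ and $\a\le\a_*$.
\end{itemize}

\step{Proof of (i)}
We use a standard estimate (\cite[Proposition 2.1]{GG}, with the covering bound of \cite{H}).
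Consider a class of sets $W$ of Vapnik--Chervonenkis dimension at most $v$, each of probability at most $t\le1$.
Then, for independent samples $x^\mu$ and independent random signs $\epsilon_\mu$,
\begin{equation}\label{VC}
\E\sup_W\Big|\sum_{\mu\le p}\epsilon_\mu\mathbf 1_W(x^\mu)\Big|
\le C\Big(\sqrt{pvt\log(e/t)}+v\log(e/t)\Big),
\end{equation}
with an absolute constant $C$. Let
\[
\omega=\sup\Big\{p^{-1}\sum_\mu|T_K(h^\mu(J))-T_K(h^\mu(J'))|:\ |J_k-J_k'|\le t\text{ for all }k\Big\}.
\]
For fixed $J,J'$ each term has mean at most $C\sqrt t$. The function
$\sign(\xi,J_k)-\sign(\xi,J_k')$ is twice the difference of the indicators of two wedges. Each wedge
is an intersection of two half-spaces and has probability at most $t$. Such intersections form a
class of dimension at most $Cn$. We apply symmetrisation, the contraction principle \cite[Theorem 4.12]{LT},
and then (\ref{VC}) to each unit separately. This gives
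\[
\limsup_n\E\omega\le C\Big(\sqrt t+\sqrt{\frac{t\log(e/t)}\a}+\frac{\log(e/t)}{\a\sqrt K}\Big).
\]
If some $J$ stores the data, the integral over the $J'$ near $J$ gives
$Z_{n,p}(-\beta U(T_K))\ge(t/3)^Ne^{-\beta p\omega}$. For infinitely many $K$ such a $J$ exists with
probability tending to one, and $\omega\le2\E\omega$ with probability at least $\frac12$. By Theorem \ref{t1}
and Lemma \ref{l7},
\[
\F_\infty(\a,-\beta U)\ge\log(t/3)-C(\a)\beta\sqrt{t\log(e/t)} .
\]
As $t$ is arbitrary, $\a$ is admissible.

\step{Proof of (ii)}
Fix $0<\delta<\frac12$, and put $\a_1=\a(1-\delta)/(1+\delta)$ and $\kappa=\delta/\sqrt{2\a}$. By
Lemma \ref{l8}(a),(c), for every path
\[
\a_1V\big(-(1+\delta)\beta U(\cdot-\kappa),\hat q\big)+S(q)
\ge(1-\delta)\big[\a V(-\beta U,\hat q)+S(q)\big]-\delta/2 .
\]
Hence
\begin{equation}\label{margin}
\F_\infty(\a_1,-\beta U(\cdot-\kappa))=o(\beta).
\end{equation}
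We now construct couplings by a randomised procedure. The parameters are chosen in this
order: a small $\nu\le\delta$, a large $\beta$, a large odd $K$, and finally $n\to\infty$. Let
$L=\lceil2\log_2\log K\rceil$ and $\delta_j=\nu8^{-j}$. Divide the units into groups of sizes
\[
K_j=\lfloor\delta_jK\rfloor\quad(1\le j\le L),\qquad K_0=K-\sum_{j\ge1}K_j\ge(1-\delta)K,
\]
and take $p=\lfloor\a_1K_0n\rfloor$.

The couplings of group $0$ are sampled from the Gibbs measure with the potential
$-\beta U(T_{K_0}-\kappa)$. Let $T^\mu$ be the resulting value of $T_{K_0}(h^\mu)$. As in the proof of
Theorem \ref{t2},
\[
\limsup_n\E U(T^\mu-\kappa)\le-\F_{K_0}(\a_1,-\beta U(\cdot-\kappa))/\a_1\beta .
\]
By Lemma \ref{l7} and (\ref{margin}) this is arbitrarily small for large $\beta$ and $K$. The weight of pattern
$\mu$ is a non-decreasing function of $T^\mu$ with values in $[e^{-\beta},1]$. Compare with the Gibbs
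measure without this pattern, under which $h^\mu$ is standard Gaussian on average. Chebyshev's association
inequality, and the bounds on the weight, give for $x>0$
\begin{equation}\label{tail0}
\P\{T^\mu\le-x\}\le e^{-x^2/2},\qquad\E(h_k^\mu)^4\le3e^\beta .
\end{equation}
Put $d_0^\mu=\min\{(\kappa-T^\mu)_+,\log K\}$. The tail bound in (\ref{tail0}) does not depend on $\beta$ and
$K$. Therefore $\limsup_n\E(d_0^\mu)^2$ is also arbitrarily small for large $\beta$ and $K$.

The other groups are trained by a randomised Hebb rule.

\begin{lemma}\label{l9}
Let $a\in\R^p$, $|a|\le\sqrt n/2$, and let $\Xi$ be a $p\times n$ standard Gaussian matrix. Using additional
randomness one can define $J\in S^{n-1}$ and a standard Gaussian vector $G\in\R^p$ with the following
properties. The conditional density of $J$ given $\Xi$ is at most $e^n$. With probability $1-o(1)$, uniformly in
$a$, we have $|\Xi J-G-a|\le\log n$.
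\end{lemma}

Suppose that $d_{j-1}\in\R^p$ is defined, and put $a=2\sqrt{K_0}\,d_{j-1}/K_j$. For large $K$ we have
$0\le a^\mu\le1$. If $|a|>\sqrt n/2$, we say that the procedure \emph{fails} and replace $a$ by $0$. Apply
Lemma \ref{l9} independently to each unit $k$ of group $j$; the matrices $\Xi_k$ of this group have not been
used yet. Put $\tilde h_k=G_k+a$. Given the past, the signs of the $\tilde h_k^\mu$ are independent, with means
at least $a^\mu/2$. So the vote
\[
Y_j^\mu=K_0^{-1/2}\sum_{k\in\text{group }j}\sign\tilde h_k^\mu
\]
has conditional mean at least $d_{j-1}^\mu$, unless the procedure fails. Let $W_j^\mu$ be this conditional mean
minus $Y_j^\mu$, and define
\[
d_j^\mu=\min\{(W_j^\mu-\kappa2^{-j})_+,\log K\}.
\]
Hoeffding's inequality gives
\begin{equation}\label{tailj}
\P\{W_j^\mu>x\}\le e^{-x^2/4\delta_j},\qquad\E(d_j^\mu)^2\le4\delta_je^{-\kappa^22^j/4\nu}.
\end{equation}
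By Markov's inequality the probability of failure is at most
$64\a\sum_{j\ge1}\delta_j^{-2}\E(d_{j-1}^\mu)^2$. We make it less than $\frac14$ by choosing first $\nu$, for the
terms $j\ge2$, and then $\beta$, for the term $j=1$.

Call a pattern \emph{bad} if $d_j^\mu=\log K$ for some $j$, or if $d_L^\mu>0$. By (\ref{tail0}),
(\ref{tailj}) and $2^L\ge\log^2K$, each pattern is bad with probability at most $e^{-c\log^2K}$, where
$c>0$ does not depend on $K$. If the procedure does not fail and $\mu$ is not bad, then
\begin{equation}\label{vote}
T^\mu+\sum_{j=1}^LY_j^\mu\ge\kappa-d_0^\mu+\sum_{j=1}^L\big(d_{j-1}^\mu-\kappa2^{-j}-d_j^\mu\big)
=\kappa2^{-L}>0 .
\end{equation}
Put $\tilde h_k=\Xi_kJ_k$ for the units of group $0$. Let $\sigma_k^\mu=\sign\tilde h_k^\mu$ if $\mu$ is not bad, and
$\sigma_k^\mu=1$ if it is bad. If there is no failure, $\sigma$ is correct by (\ref{vote}). With
probability $1-o(1)$,
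\[
|(\sigma_k\circ\Xi_kJ_k)_-|\le\log n+\Big(\sum_{\mu\text{ bad}}(\tilde h_k^\mu)^2\Big)^{1/2}.
\]
By the Cauchy--Schwarz inequality,
$\E\sum_k\sum_{\mu\text{ bad}}(\tilde h_k^\mu)^2\le C(\a,\beta)K^2e^{-c\log^2K/2}\,n$. The coefficient of $n$ decays faster
than any power of $K$. So for all large $K$ the event (\ref{almost}) has probability at least
$\frac12$ for large $n$. Proposition \ref{p2} then forces
\[
(1-\delta)\a_1\le\a_1K_0/K\le(1+\delta)\a_c({\rm Maj}_K).
\]
Letting $K\to\infty$ and $\delta\to0$, we get the first part of (ii).

For the second part, note that $\sign h_k^\mu\ne\sign\tilde h_k^\mu$ implies $|\tilde h_k^\mu|\le n^{-1/4}$ or
$|h_k^\mu-\tilde h_k^\mu|>n^{-1/4}$. With probability tending to one this happens for $o(n)$ pairs $(k,\mu)$.
Hence, for large $K$ and with probability at least $\frac12$, the constructed $J$ makes at most $p/K$ errors. Given the patterns,
the density of $J$ is at most $e^{\beta p+N}$. Therefore, with probability at least $\frac13$, the couplings with
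at most $p/K$ errors have volume at least $\frac14e^{-\beta p-N}$. Theorem \ref{t1} now gives, for every $\beta'>0$,
\[
\F_K((1-\delta)\a_1,-\beta'U)\ge\F_K(\a_1K_0/K,-\beta'U)\ge-\a\beta-1-\a\beta'/K .
\]
Let $K\to\infty$ and then $\beta'\to\infty$. By Lemma \ref{l7} and monotone convergence,
$\F_\infty((1-\delta)\a_1,\log\theta)\ge-\a\beta-1$. Thus $(1-\delta)\a_1\le\a_*$, and we let $\delta\to0$. This
completes the proof of Theorem \ref{t3}. \qed

\pf{Corollary \ref{c1}}
The upper bound follows from (\ref{count}), since $\log_2e<2$. For the lower bound we compute two moments:
\[
\E\Theta_{n,p}=2^{-p},\qquad\E\Theta_{n,p}^2=4^{-p}\,\E\Big(1+\prod_k\rho(R_k)\Big)^p .
\]
Here the $R_k$ are independent, with density at most $\sqrt n(1-R^2)^{(n-3)/2}$. Write $|R_k|=\cos\vartheta_k$, let
$\vartheta\in(0,\pi/2]$ be the mean of the $\vartheta_k$, and put $x=1-2\vartheta/\pi$. By concavity,
$\prod|\rho(R_k)|\le x^K$ and $\prod\sin\vartheta_k\le\sin^K\vartheta$. Let $\a'=\log_2(K\log_2K)-2$. We claim that for
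large $K$
\begin{equation}\label{second}
\a'\log(1+x^K)\le-\log\sin\vartheta\qquad(0<\vartheta\le\pi/2).
\end{equation}
Then for $\a<\a'$ and large $n$ we have $\E\Theta_{n,p}^2\le(2\sqrt n)^K(\E\Theta_{n,p})^2$. So
$\P\{\Theta_{n,p}>0\}\ge(2\sqrt n)^{-K}$, and Theorem \ref{t2} gives $\a_c({\rm Par}_K)\ge\a'$.

If $x\le\frac12$, the right side of (\ref{second}) is at least $x^2\ge\a'x^K$. If
$K^{-1/2}\le\vartheta\le\pi/4$, the left side is $o(1)$ and the right side is at least $\log\sqrt2$. If
$\vartheta\le K^{-1/2}$, put $t=2K\vartheta/\pi$, so that $x^K\le e^{-t}$. For $t\ge1$ use
$\log(1+e^{-1})<\frac12\log2$ and $-\log\sin\vartheta\ge\frac12\log K$. For $t\le1$ use
$\log(1+e^{-t})\le\log2-t/4$ and
\[
\frac{\a't}4-\log\vartheta=\frac{\a't}4+\log\frac{2K}{\pi t}\ge\log\frac{e\a'K}{2\pi}\ge\a'\log2 .\qquad\qed
\]

\pf{Proposition \ref{p1}}
We may assume that $p\ge N$ and $|w|=1$. After a small perturbation we may also assume that
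$(\xi,J_k)\ne0$ almost surely for a new pattern $\xi$. For such fixed $(J,w)$ the variable
$T^\mu=y^\mu\sum_kw_k\sign h_k^\mu$ is a sum of independent symmetric signs with coefficients $w_k$. By Khintchine's
inequality $\E T_-^\mu\ge c$. If $(J,w)$ stores the data, all $T_-^\mu$ vanish. Let $P$ be the probability in question.
By symmetrisation and contraction,
\[
cpP\le\E\sup_{J,w}\Big|\sum_\mu(T_-^\mu-\E T_-^\mu)\Big|
\le4\E\sup_{J,w}\Big|\sum_\mu\epsilon_\mu T^\mu\Big|
\le4\Big(\sum_k\E\sup_{J_k}\Big|\sum_\mu\epsilon_\mu\sign h_k^\mu\Big|^2\Big)^{1/2}.
\]
Each supremum on the right has mean at most $C\sqrt{pn}$, by (\ref{VC}) with $t=1$. Its variance is at most $Cp$, by the
Efron--Stein inequality. Hence $cpP\le C\sqrt{pN}$. \qed

\section{Auxiliary Results}

For a scalar path put $\chi_l=\chi_q(q^l)$. Then
\begin{equation}\label{chi}
\chi_l=\sum_{j=l+1}^{r+1}m_j(q^j-q^{j-1})=1-m_lq^l-\int_{m_l}^1q,\qquad\chi_q(0)=\chi_0,
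\end{equation}
and integration in (\ref{S}) gives
\begin{equation}\label{Sd}
2S(q)=\frac{q^0}{\chi_0}+\sum_{l=1}^r\frac1{m_l}\log\frac{\chi_{l-1}}{\chi_l}+\log\chi_r .
\end{equation}
We also use the following Gaussian integral, valid for $d<0$ and for $d>mv$:
\begin{equation}\label{gauss}
\frac1m\log\E\exp\frac{m(h+\sqrt vG)^2}{2d}=\frac{h^2}{2(d-mv)}+\frac1{2m}\log\frac d{d-mv}.
\end{equation}

\pf{Lemma \ref{l1}}
By (A), $V(\vp,q)=\E\log\la e^{\vp(y,h)}\ra$. Here $h$ is $z^{r+1}$ plus the sum of the marks $z^0,\dots,z^r$ leading to
$\gamma$, and $\la\cdot\ra$ is the average over $\gamma\sim(v_\gamma)$ and $z^{r+1}$.

(a) For any probability measure,
$|\log\la e^\vp\ra-\log\la e^{\vp'}\ra|\le e^{2b}\la|\vp-\vp'|\ra$. Apply this to the above representation. For $Z_{n,p}$,
replace $\vp$ by $\vp'$ in one pattern at a time, and apply it to the Gibbs measure of the other patterns. In both cases
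$h$ is standard Gaussian on average.

(b) Adding points $m_l$ does not change $V$, so we may assume that the paths have the same $m_l$. Let $\tilde\E$ refer to
the chain $h^l=z^0+\dots+z^l$ in which the step $z^l$, $l\ge1$, is reweighted by $e^{m_l(X_l(h^l)-X_{l-1}(h^{l-1}))}$.
Differentiation of (\ref{V}) shows that $\partial_kX_l(h^l)$ is a martingale for this chain, and that
\[
\tilde\E\big[\partial_k^2X_{l-1}+m_l(\partial_kX_{l-1})^2\big]=\tilde\E\big[\partial_k^2X_l+m_l(\partial_kX_l)^2\big].
\]
One half of the right side is the derivative of $V$ with respect to the variance of $z_k^l$, also for $l=0$. Hence
\[
\partial V/\partial q_k^l=-\tfrac12(m_{l+1}-m_l)\,\tilde\E(\partial_kX_l)^2 .
\]
So the derivative of $V$ along the segment from $q$ to $\tilde q$ has the form $\frac12\sum_k\int w_k(q_k-\tilde q_k)$,
where $w_k$ is a non-decreasing step function with $0\le w_k\le\|\nabla\vp\|_\infty^2$. Writing $w_k$ as a non-negative
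combination of the indicators of intervals $[s,1)$, we obtain (b).

(c) Each moment of the bounded variable $\la\exp\sum_{\mu\le j}\vp\ra$ is the mean of a bounded continuous function of
finitely many entries of the array. This function is the same for random measures and for paths. Thus the two sequences of
variables have the same limit law. Their logarithms lie between $\la\sum\vp\ra$ and $jC$, so they are bounded in $L^2$, and their
means have the same limit. For a path the mean is $jV$, since the recursion (\ref{V}) is additive over independent patterns. \qed

\pf{Lemma \ref{l2}}
Let $\mathcal L$ be the logarithm of the partition function, so that $\Phi_n=\E\mathcal L$. Apply (A), taking as the root mark the
patterns, the fields $g_j$ and the level $0$ part of $\zeta$. Adding a pattern changes $X_0$ by at most $\|\vp\|_\infty$.
As a function of the remaining standard Gaussian variables of the root, $X_0$ is Lipschitz with constant $C(\sqrt n+\Lambda)$.
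The Poisson and Gaussian Poincar\'e inequalities give ${\rm Var}\,\mathcal L\le Cn$.

Fix $j$. We have $\partial_{u_j}\mathcal L=\Lambda2^{-j}\la g_j\ra$ and
$\partial_{u_j}^2\Phi_n=\Lambda^24^{-j}\E\la(g_j-\la g_j\ra)^2\ra$. The derivative of a convex function lies between its
difference quotients with step $\eta=n^{-1/4}$. So at a regular point
\[
\E|\partial_{u_j}\mathcal L-\partial_{u_j}\Phi_n|\le2n\eta+C\sqrt n/\eta\le Cn^{3/4}.
\]
Together with $\partial_{u_j}^2\Phi_n\le2n$, this gives $\E\la|g_j-\E\la g_j\ra|\ra\le C2^jn^{3/4}/\Lambda=o(\Lambda)$.
For a function $\psi$ of the overlaps of $i_0$ replicas, integration by parts yields
\[
\E\la\psi\,g_j(J^1)\ra=\Lambda2^{-j}u_j\,\E\Big\la\psi\Big(\sum_{i\le i_0}M_j(R^{1i})-i_0M_j(R^{1,i_0+1})\Big)\Big\ra,
\]
and $\E\la g_j\ra=\Lambda2^{-j}u_j(1-\E\la M_j(R^{12})\ra)$. The left side equals
$\E\la\psi\ra\E\la g_j\ra+o(\Lambda)$. So every limit array satisfies (\ref{GG}), and (B) applies.

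Finally, $\partial_{u_j}^2\Phi_n$ and the second difference divided by $\eta^2$ are non-negative. By (\ref{du}), their integrals over
$u_j\in[\frac12,\frac32]$ are at most $C4^{-j}\Lambda^2$. Markov's inequality and summation over $j$ bound the measure of the
non-regular points by $C\Lambda^2/n$. \qed

\pf{Lemma \ref{l3}}
By (A) the left side is a sum over $k$, so let $K=1$. The average of $e^{(x,\zeta)}$ over a sphere centred at $0$ increases with the
radius. Restricting the integral $\int e^{(x,\zeta)-b|x|^2/2}dx$ to $n\le|x|^2\le n+1$, we get for any $b>0$
\[
\log\int e^{\sqrt n(J,\zeta)}dJ\le\frac n2(b-1-\log b)+\frac{|\zeta|^2}{2b}+\frac b2+C\log n .
\]
Put $d_0=1/\chi_0$, $d_l=d_{l-1}+m_l(\tau^l-\tau^{l-1})$ and $b=d_r\le1/\chi_0+\tau^r$. By (A) and (\ref{gauss}), up to the error
allowed in the lemma, $\frac2n\Phi_n(0,\tau,0)+\int\tau q$ is at most
\[
D=b-\tau^r+\int_0^1\tau q-1-\log b+\sum_{l=1}^r\frac1{m_l}\log\frac{d_l}{d_{l-1}}+\tau^0\chi_0 .
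\]
Let $x_l=d_l\chi_l$, so that $x_0=1$. By (\ref{chi}),
\[
\int_0^1\tau q-\tau^r=-\tau^0\chi_0-\sum_{l=1}^r(d_l-d_{l-1})\Big(\frac{\chi_l}{m_l}+q^l\Big)
=-\tau^0\chi_0-\sum_{l=1}^r\frac{x_l-x_{l-1}}{m_l}-bq^r+\frac{q^0}{\chi_0}.
\]
Put $I(x)=x-1-\log x\ge0$. Using (\ref{Sd}) and $b(1-q^r)=x_r$, we find
\[
D-2S(q)=I(x_r)-\sum_{l=1}^r\frac{I(x_l)-I(x_{l-1})}{m_l}
=-\sum_{l=1}^r\Big(\frac1{m_l}-\frac1{m_{l+1}}\Big)I(x_l)\le0 .\qquad\qed
\]

\pf{Lemma \ref{l4}}
(a) It is enough to take $K=1$. By (\ref{gauss}), $-2V(\psi_\e,q)$ is the right side of (\ref{Sd}) with each $\chi_l$ replaced by
$\chi_l+\e$. For the path $q/(1+\e)$ the numbers (\ref{chi}) equal $(\chi_l+\e)/(1+\e)$. Hence
$-V(\psi_\e,q)=S(q/(1+\e))+\frac12\log(1+\e)$.

(b) The law of $H$ is invariant under rotations of each $J_k$. So we may assume that the new pattern is
$\xi_k=|\xi_k|e_n$. Let $t_k$ be the last coordinate of $J_k$, and let $Z(t)$ be the average of $e^H$ over the slice with given
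$t=(t_1,\dots,t_K)$. This slice is the model in dimension $n-1$ with the overlaps $R_k$ replaced by $(1-t_k^2)R_k+t_k^2$. The
variances of the Gaussian fields are unchanged, and the overlaps change by at most $2t_k^2$. Gaussian interpolation gives
\[
|\E\log Z(t)-\Phi_{n-1}|\le C\Big(\lambda\|\nabla\vp\|_\infty^2+\Lambda^2\sum_jj4^{-j}\Big)|t|^2\le Cn|t|^2 .
\]
The $t_k$ are independent, with density proportional to $(1-t_k^2)^{(n-3)/2}$. Reweight this law by
$\e^{-1/2}e^{-|\xi_k|^2t_k^2/2\e}$. Let $c_k$ be the normalising constant and $\E_t$ the new average. By Jensen's inequality,
\[
\Phi_n+\E\log\la e^{\psi_\e}\ra=\sum_k\E\log c_k+\E\log\E_tZ(t)\ge\sum_k\E\log c_k+\Phi_{n-1}-Cn\,\E\E_t|t|^2 .
\]
The original density decreases in $|t_k|$, so $\E\E_tt_k^2\le\e\E|\xi_k|^{-2}=\e/(n-2)$. Finally,
$c_k\to(1+\e)^{-1/2}$ in probability and $-|\xi_k|^2/2\e n\le\log c_k\le-\frac12\log\e$. Thus
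$\E\log c_k\to-\frac12\log(1+\e)$. \qed

\pf{Lemma \ref{l5}}
The bound on $\|\Xi\|$ is standard. A submatrix in question, transposed if necessary, maps $\R^j$ to $\R^i$, with
$n\le i\le2n$ and $i-j\ge\delta n$. Suppose that its norm is at most $B\sqrt n$ and that it has a singular value below $c\sqrt n$.
Then some point of a $(c/B)$-net of $S^{j-1}$ has an image of norm at most $2c\sqrt n$. This has probability at most
$(3B/c)^j(Cc)^i\le(C'B)^{2n}c^{\delta n}$. There are at most $(eA)^{2n}$ submatrices. It remains to take $C(\delta)$ large. \qed

\pf{Lemma \ref{l6}}
Let $d=2|b_-|/(c\sqrt n)$. By the minimax theorem it suffices to show that $(x,b)+d|\Xi^Tx|\ge0$ for every unit vector $x\ge0$.
We may assume that $(x,b)<0$. Then the sum of the $x_\mu$ over $\{\mu:b_\mu\ge\eta\}$ is at most $|b_-|/\eta$. Remove from this set of
indices those of the $m'$ largest $x_\mu$, and let $x''$ be the restriction of $x$ to what remains. Then
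$|x''|\le|b_-|/(\eta\sqrt{m'})\le c/4B\le\frac14$. The vector $x-x''$ has at most $m+m'$ non-zero coordinates. Therefore
\[
|\Xi^Tx|\ge\tfrac34c\sqrt n-B\sqrt n\,|x''|\ge\tfrac12c\sqrt n,
\]
and $(x,b)+d|\Xi^Tx|\ge-|b_-|+|b_-|=0$. \qed

\pf{Lemma \ref{l7}}
We first show that
\begin{equation}\label{clt}
\sup_q|V(\vp(T_K),q)-V(\vp,\hat q)|\to0 .
\end{equation}
Use the representation from the proof of Lemma \ref{l1}, and approximate the logarithm by polynomials on
$[e^{-\|\vp\|_\infty},e^{\|\vp\|_\infty}]$. It is then enough to compare the $j$-th moments of $\la e^\vp\ra$ for each $j$. Given the leaves
$\gamma^1,\dots,\gamma^j$, the vector $(T_K(h^i))_{i\le j}$ is $K^{-1/2}$ times a sum of $K$ independent centred vectors with entries $\pm1$.
Its covariance matrix has unit diagonal and off-diagonal entries $\hat q^{\gamma^i\wedge\gamma^{i'}}$. By Lindeberg's replacement argument, the
mean of a given bounded Lipschitz function of this vector differs from the Gaussian one by $o(1)$, uniformly in $q$ and in the leaves. This proves
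(\ref{clt}), and hence $\liminf\F_K\ge\F_\infty$.

Conversely, take a path $q$ of dimension $K'$. Repeat its coordinates $\lfloor K/K'\rfloor$ times and complete it by zero coordinates to
dimension $K$. The entropy of the new path tends to $S(q)$. Its scalar path has the same $m_l$ as $\hat q$, and its values tend to those of
$\hat q$. By (\ref{clt}), $\limsup\F_K\le\a V(\vp,\hat q)+S(q)$. \qed

\pf{Lemma \ref{l8}}
(a) For each $x$, $\chi_Q(x)$ is a concave non-increasing function of the scalar path $Q$. So $S$ is convex and non-decreasing. Since
$\rho(x)\le x$ on $[0,1]$, we get $S(\hat q)\le S(q)$. Next, $\chi_Q(x)\le\min(\chi,1-x)$, and so
\[
2S(Q)\ge\int_0^{1-\chi}\Big(\frac1\chi-\frac1{1-x}\Big)dx=\frac1\chi-1-\log\frac1\chi\ge\frac1{2\chi}-1 .
\]

(b) Let $v_l=Q^l-Q^{l-1}$, so that $\chi=\sum_{l\ge1}m_lv_l$. Levels with $v_l=0$ can be omitted. The dual form of the Gaussian transport
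inequality \cite{BG} states that $\log\E e^{g(G)}\le\E\sup_c[g(G+c)-c^2/2]$. Hence
\[
X_{l-1}(h)\le\E\sup_c\big[X_l(h+z^l+c)-c^2/2m_lv_l\big].
\]
Iterate this and move the suprema inside the expectations. The minimum of $\sum c_l^2/m_lv_l$ under the condition $\sum c_l=c$ is $c^2/\chi$. So
\[
V(\log\theta,Q)\le\E\sup_c\big[\log\theta(G+c)-c^2/2\chi\big]=-\E G_-^2/2\chi=-1/4\chi .
\]

(c) A Gaussian change of measure and H\"older's inequality give, for any bounded $X$,
\[
\frac1{m_l}\log\E e^{m_lX(h+c_l+z^l)/(1+\delta)}\le\frac1{(1+\delta)m_l}\log\E e^{m_lX(h+z^l)}+\frac{c_l^2}{2\delta m_lv_l}.
\]
Apply this for $l=r+1,\dots,1$, starting from $X=(1+\delta)\vp(\cdot-\kappa)$, with $c_l=\kappa m_lv_l/\chi$. The shifts add up to $\kappa$, and the
last terms add up to $\kappa^2/2\delta\chi$. We obtain $V(\vp,Q)\le V(X,Q)/(1+\delta)+\kappa^2/2\delta\chi$. \qed

\pf{Lemma \ref{l9}}
Write $a=|a|e$ with $|e|=1$, and let $x=\Xi^Te$. With probability $1-o(1)$ we have $0.9\sqrt n\le|x|\le1.1\sqrt n$. In that case choose $J$
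uniformly in the band $\{J:\big|(x,J)-|a|\big|\le1\}$, whose measure is at least $e^{-n}$ for large $n$. Otherwise choose $J$ uniformly on the sphere.
The matrix $(I-ee^T)\Xi$ is independent of $(x,J)$. So, with an independent standard Gaussian number $g$, the vector
$G=(I-ee^T)\Xi J+ge$ is standard Gaussian in $\R^p$. On the band, $|\Xi J-G-a|\le1+|g|$. \qed

\end{document}
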